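# Equivalence of Attributed Tree Transducers is Decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Attributed tree transducers are the tree counterpart of deterministic two-way transducers. With regular look-around, they define the same functions as MSO transductions followed by unfolding. We prove that their equivalence problem is decidable, which answers a question going back to Courcelle and Franchi-Zannettacci (1982). More generally, we decide equivalence of tree-walking transducers whose weights are noncommutative polynomials and whose silent moves are deterministic. The proof describes each context by a linear relation over the free skew field. A factorization theorem for trees then guides the construction of finitely many pumping patterns that contain a counterexample whenever there is one.

## 1 Introduction

Regular functions of words can be described by deterministic two-way transducers, by MSO transductions and by combinator expressions [1, 8], and their equivalence is decidable [14]. Dave, Gastin and Krishna [8] obtain their expressions by cutting two-way runs into steps, along a factorization in which only idempotents are iterated. They ask how far this technique extends to trees, and to settings that involve counting. We follow both directions, with the equivalence problem as our goal.

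A two-way transducer on trees walks on its input and sends one copy of itself to each child of the output node that it creates. This is the *attributed tree transducer* (ATT) [13], an abstraction of Knuth's attribute grammars [17]. With regular look-around, ATTs define exactly the MSO transductions from trees to term graphs followed by unfolding [3]. Their outputs can be exponentially large.

Courcelle and Franchi-Zannettacci [7] studied the equivalence problem in 1982 and solved it for non-nested separated systems; see also [24]. Equivalence is decidable for top-down transducers [12], even with string outputs [23], and for MSO tree transductions without sharing [11]. To our knowledge the general problem has remained open, even when the inputs are words; see [18, 19] for background.

**Our Contributions.** We settle the general problem.

**Theorem 1.** *Equivalence is decidable for deterministic attributed tree transducers with regular look-around, and hence for MSO tree transductions with unfolding.*

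The theorem also holds for circular transducers, when their outputs are read as infinite trees. It follows from a result on *weighted tree-walking transducers* (WTTs). Such a machine maps a tree to a power series in noncommuting output letters. It may branch and loop, but a move that produces no output must be deterministic.

**Theorem 2.** *It is decidable whether two WTTs agree on a regular tree language.*

The following consequence is a two-way version of the two-tape case of the theorem of Harju and Karhumäki [15].

**Corollary 3.** *Equivalence is decidable for deterministic two-tape automata with one two-way head and one one-way head.*

**An Example.** Let $b_n$ be the complete binary tree of height $n$, and map the word $a^n\#a^m$ to $h(b_n,b_m,b_{n+m})$. One ATT builds the third argument on top of the first, and another builds it on top of the second. Their term graphs are in general not isomorphic, but the unfoldings coincide. If $P$ is the sum of the letters "left child" and "right child", the reason is the identity $P^nP^m=P^mP^n$. In general we must handle identities between sums of paths that visit the same part of the input many times.

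**The Method.** We replace the steps of [8] by a matrix of series, and measure by a *rank* how much information passes through a context. A *pattern* is a tree in which some fixed contexts may be repeated. There are three main ingredients.

1. There are finitely many fixed contexts such that one of them can be inserted, without losing rank, into every long product of contexts (Section 3).
2. The maximal rank of the instances of a pattern is computable (Section 5).
3. A counterexample with many suitably placed repetitions of the same context can be shortened (Section 6).

The first statement is not effective. However, the second lets us check enough of it for a guessed set of contexts. Section 7 combines the three.

Skew fields and matrix evaluations were used for one-way automata in [15, 25]. Pumping by rank comes from the theory of linear semigroups [21], and triangular evaluation from noncommutative function theory [16]. Section 3 proves an analogue of the Ritt–Raudenbush basis theorem [22]. It borrows restricted power series from [9], and the idea of maximal contact from resolution of singularities.

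## 2 Tree-Walking Transducers

### 2.1 Trees, contexts and runs

The input alphabet is finite and sorted: each letter has a result sort and a list of argument sorts. Some sorts are *final*. Trees are finite and well sorted, and each node has an edge above it. A *context* is a tree with one hole, and its *spine* is the path to the hole. We write $cc'$ and $ct$ for substitution into the hole. A *loop* is a nonempty context whose root and hole have the same sort.

Labelling trees by the run of a tree automaton turns any regular tree language into the set of trees of final sort. In the same way, we may add MSO-definable information to the labels. We remove useless sorts, so that every context occurs in a tree of final sort.

Let $\Gamma$ be a finite set of noncommuting letters. A WTT has a finite set of states $Q=Q^\downarrow\sqcup Q^\uparrow$, and we put $N=|Q|$. A configuration is an edge together with a state, which points to the node to be read next. The *entries* of a letter are the configurations on its incident edges that point to it, and its *exits* are those that point away. Each entry has one rule, of one of two kinds:

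- a *silent* rule names a single exit, with weight $1$;
- a *productive* rule gives each exit a weight in $\mathbb Q\langle\Gamma\rangle$ with zero constant term.

The weight of a run is the product of the weights of its moves, in order. Configurations on a silent cycle are MSO-definable and contribute to no completed run. We replace their rules by zero, and so assume that there are no silent cycles.

For a context $c$, let $S_c[q,q']$ be the total weight of the runs that enter $c$ in state $q$ and leave it in state $q'$. The directions of the states determine which ends of $c$ are used. For a tree $t$, define the $Q^\downarrow\times Q^\uparrow$ matrix $S_t$ likewise. These are matrices of rational series. Since silent moves are deterministic, the coefficient of a word of length $n$ is bounded by $C^n$, where $C$ depends only on the transducer.

The WTT computes $f(t)=\iota S_t\omega$ for given rational vectors $\iota,\omega$. Differences of such functions are computed by disjoint unions. So Theorem 2 amounts to deciding whether $f$ vanishes on all trees of final sort. We fix a WTT from now on.

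The constant term $S_c(0)$ is the *type* of $c$. It is the table of the silent runs that enter and leave $c$. Such tables compose in a finite monoid, as in [8].

### 2.2 ATT to WTT

An ATT has the same configurations. Its downward states are the synthesized attributes, and its upward states are the inherited ones. The rule of an entry is a term over a ranked output alphabet, whose leaves may be exits. The output is obtained by unfolding the rules from an initial configuration. An extra root letter carries the rules of the root.

*Proof of Theorem 1 and Corollary 3 from Theorem 2.* Put the look-around of both ATTs into the labels. Their domains are MSO-definable, so we can test them for equality and restrict to the common domain.

Let $\Gamma$ consist of the pairs $(g,i)$, where $g$ is an output symbol and $0\le i\le\operatorname{arity}(g)$. Encode an output node with label $g$ by the word $(g_1,i_1)\cdots(g_k,i_k)(g,0)$ that describes the path to it. A tree, finite or infinite, is determined by the sum of these words over its nodes.

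A WTT computes this sum. A rule consisting of a single exit stays silent. Any other rule becomes productive, and the weight of an exit is the sum of the paths to its occurrences. The words encoding the nodes of the rule itself lead to a new state, which leaves the input silently through the root. This proves Theorem 1.

For Corollary 3, regard the two-way tape as a monadic tree. Simulate the reading of a new letter on the one-way tape, including its end marker, by branching over all letters and outputting the chosen one. All other moves are silent. By determinism, the WTT computes the characteristic series of the accepted contents of the one-way tape. ∎

### 2.3 The free skew field

Let $\mathbb D$ be the free skew field on $\Gamma$ over $\mathbb Q$. We use the following facts [2, 4, 5].

**(F1)** $\mathbb D$ contains the rational series. Its arithmetic and its zero test are effective.

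**(F2)** Every matrix $M$ over $\mathbb D$ can effectively be written as $bL^{-1}c$, where $b,c$ are matrices over $\mathbb Q$ and $L$ is affine in $\Gamma$. We say that $M$ is *defined* at $X\in(\mathbb C^{d\times d})^\Gamma$ if $L(X)$ is invertible for some such representation. The value $M(X)$ is independent of the representation, respects sums and products, and has rank at most $d\cdot\operatorname{rank}M$. Any finitely many matrices are defined at generic points of size $d$, for all multiples $d$ of some computable integer.

**(F3)** If a skew field of characteristic zero has infinite dimension over its centre, then $\mathbb D$ embeds in an ultrapower of it. This is Amitsur's theorem on rational identities.

An *exponential polynomial* in $m\in\mathbb N^k$ is a finite sum $\sum_\chi p_\chi(m)\chi(m)$, where the $p_\chi$ are polynomials and the $\chi$ are characters of $\mathbb Z^k$. This expression is unique, and is determined by the values at points with large coordinates. The exponential polynomials with characters in a given torsion-free group form an integral domain.

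### 2.4 The rank of a context

Let $R_c$ be the set of pairs $(x,y)\in\mathbb D^Q\times\mathbb D^Q$ such that
$$(x^\downarrow,y^\uparrow)=S_c\,(y^\downarrow,x^\uparrow).$$
Here $x$ is placed on the top edge and $y$ on the edge of the hole. Read as linear equations, the rules determine the vectors on all inner edges uniquely, because there are no silent cycles. Hence $R_{cc'}$ is the composition of the relations $R_c$ and $R_{c'}$.

The relation $R_c$ is a right subspace of dimension $N$. Let $\operatorname{dom}c$ and $\operatorname{im}c$ be its two projections. Put $\ker c=\{x:(x,0)\in R_c\}$ and $\operatorname{ind}c=\{y:(0,y)\in R_c\}$. Then $R_c$ induces an isomorphism
$$\operatorname{dom}c/\ker c\longrightarrow\operatorname{im}c/\operatorname{ind}c.$$
The dimension of these spaces is the *rank* $\operatorname{rk}(c)$. It equals $N-\dim\ker c-\dim\operatorname{ind}c$, which is the sum of the ranks of the two diagonal blocks of $S_c$.

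**Lemma 4.**

1. *We have $\operatorname{rk}(uv)\le\min(\operatorname{rk}u,\operatorname{rk}v)$. If $\operatorname{rk}(uv)=\operatorname{rk}(v)$, then $\operatorname{rk}(uvw)=\operatorname{rk}(vw)$ for all $w$, and symmetrically.*
2. *Suppose that $ay=y'a$ and $\operatorname{rk}(ay)=\operatorname{rk}(a)$, where $y$ is a loop. One can compute injective matrices $[P\ K]$ and $[P'\ K']$, and an invertible matrix $g$, such that for all $m\ge0$,*
$$R_{ay^m}=\{(P\xi+K\eta,\ P'g^m\xi+K'\eta'):\xi,\eta,\eta'\}.\tag{1}$$
3. *Under the same hypotheses, $f(pat)\ne0$ implies $f(pay^mt)\neq0$ for some $m\ge1$.*

*Proof.* (1) We have $\operatorname{im}(uv)\subseteq\operatorname{im}v$ and $\operatorname{ind}(uv)\supseteq\operatorname{ind}v$. If the ranks are equal, both inclusions are equalities. They remain equalities after composing with $R_w$.

(2) The context $a$ is both a prefix and a suffix of $ay$, so $a$ and $ay$ have the same four subspaces. Their induced isomorphisms differ by an automorphism $g$ of $\operatorname{im}a/\operatorname{ind}a$. Each coset in this quotient has the form $R_a(x)$, and $R_y$ maps it onto its image under $g$. Formula (1) follows by iteration.

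(3) Consider the equations of $pay^mt$, using (1) for the middle part. At the root, add an unknown $e\in\mathbb D$ and the equations $x^\uparrow=\omega e$ and $\iota x^\downarrow=0$. This system has only the zero solution if and only if $f(pay^mt)\ne0$.

Choose a maximal square submatrix that is invertible for $m=0$. Evaluate at a point where its inverse, $g^{-1}$ and all the data are defined. Its determinant is then a nonzero exponential polynomial in $m$, so it is nonzero for some $m\ge1$. ∎

### 2.5 Patterns

A loop $z$ is *stable* if $\operatorname{rk}(z^2)=\operatorname{rk}(z)$. Then (1) applies with $a=y=z$. We call $z$ *neat* if, in addition, $g$ is defined and invertible at a specified rational point $X^0$, and the eigenvalues of $g(X^0)$ generate a torsion-free group.

Every stable loop has a computable neat power. Indeed, choose $X^0$ where $g$ is defined and invertible. Passing to $z^k$ replaces $g$ by $g^k$. It suffices that $k$ be a multiple of the order of every root of unity in the splitting field of $g(X^0)$.

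A *box* $[z]$ is a new unary letter that stands for a neat loop $z$. A *pattern* is a tree or context that may contain boxes. Its *instances* are obtained by replacing the $j$-th occurrence of a box, say $[z_j]$, by $z_j^{2+m_j}$, for arbitrary $m\in\mathbb N^k$.

Write the equations of an instance, using (1) at each box. They show that the nonvanishing of $f$ is a full-rank condition on a computable matrix
$$M(m)=A+B\,G^m\,C,\qquad G^m=\operatorname{diag}(g_1^{m_1},\dots,g_k^{m_k}),\tag{2}$$
with $A,B,C$ over $\mathbb D$. Likewise, the rank of an instance of a context pattern is a constant plus the rank of such a matrix. For this, take the direct sum of the systems that define $\ker$ and $\operatorname{ind}$.

Call a size *suitable* if it is a multiple of the sizes of all the points $X_j^0$.

**Lemma 5.** *The eigenvalues of $g_j$ at $X_j^0$ and at finitely many independent generic points of suitable sizes generate a torsion-free group. Consequently, finitely many matrices of the form (2) attain their maximal ranks at a common $m$.*

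*Proof.* Specialize each generic point to a direct sum of copies of $X_j^0$, and extend this specialization to a place that is trivial on $\mathbb C$. The place maps our group into the group generated at $X^0_j$. It fixes roots of unity, so the first claim follows.

For each matrix, choose a square submatrix that attains the maximal rank for some $m$. At a generic point of a large suitable size, the determinants of these submatrices are nonzero elements of an integral domain of exponential polynomials. Their product is therefore nonzero somewhere. ∎

## 3 Finitely Many Loops Suffice

Say that $z$ *fits* $a$ if
$$\operatorname{rk}(a)=\operatorname{rk}(az)=\operatorname{rk}(za)=\operatorname{rk}(z).$$
By Lemma 4(1), if a stable loop fits $a$, then so do its powers. The existence of fitting loops rests on the following theorem, whose proof occupies Sections 3.1–3.3.

**Theorem 6.** *Let $M_1,M_2,\dots$ be matrices of noncommutative polynomials over $\mathbb Q$ in $k$ variables, and let $\rho_j\in\mathbb N$. On $\mathbb D^k$, the conditions $\operatorname{rank}M_j\le\rho_j$ all follow from finitely many of them.*

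**Proposition 7.** *For every semigroup $\mathcal S$ of loops there are an integer $L$ and a finite set $Z\subseteq\mathcal S$ of neat loops with the following property. For all $c_1,\dots,c_L\in\mathcal S$, some $z\in Z$ fits some product $c_i\cdots c_j$.*

*Proof.* For fixed contexts $u,v$, the matrix $S_{ucv}$ is a Schur complement of a matrix that is polynomial in $\Gamma$ and in the entries of $S_c$. So Theorem 6 applies to the sets $\{c:\operatorname{rk}(ucv)\le\rho\}$. By Alexander's subbase lemma, they generate the closed sets of a Noetherian topology on $\mathcal S$. In particular, the subspace $\mathcal S_\rho$ of loops of rank $\rho$ has finitely many irreducible components.

By Ramsey's theorem, a long enough product has three consecutive factors $a',a,a''$ in one component $Y$ of some $\mathcal S_\rho$, with $\operatorname{rk}(a'a)=\operatorname{rk}(aa'')=\rho$. By irreducibility, there is $y\in Y$ with $\operatorname{rk}(ay)=\operatorname{rk}(ya)=\rho$.

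By irreducibility again, there is $y'\in Y$ such that $yy'$, $y'y$ and $y'a$ have rank $\rho$. Indeed, these three open conditions on $y'$ hold at $a$, $a$ and $a'$ respectively. By Lemma 4(1), $yy'$ is stable and fits $a$. So a neat power of it fits $a$.

The loops of rank $\rho$ fitted by a given $z$ form an open subset of $\mathcal S_\rho$. Finitely many of these sets cover their union. ∎

### 3.1 Star products

Let $F$ be a field of characteristic zero with commuting derivations $\delta_1,\delta_2$. Then $F((\hbar))$ is a skew field for the product
$$a*b=\sum_{i\ge0}\frac{\hbar^i}{i!}\,\delta_1^i(a)\,\delta_2^i(b).$$
For a field $E$, let $W(E)$ be this skew field for $F=E((\zeta_1))((\zeta_2))$ and $\delta_i=\partial/\partial\zeta_i$. The rank of a matrix over $E[[\hbar,\zeta]]$ will mean its rank over $W(E)$. It is invariant under field embeddings of $E$.

For central variables $t=(t_1,\dots,t_r)$, the ring $(E[[t,\hbar,\zeta]],*)$ is $\hbar$-adically complete, and modulo $\hbar$ it is a commutative Noetherian domain. So it is a Noetherian domain, and hence an Ore domain. This has two consequences for matrices over it.

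**(W1)** The rank is the same under every embedding of the ring in a skew field.

**(W2)** Setting $t=0$ does not increase the rank. Indeed, a matrix that is invertible at $t=0$ is invertible over $W(E)[[t]]$.

Fix an uncountable differentially closed field $K$ of characteristic zero with two commuting derivations [20]. It is algebraically closed, and every nonzero linear differential operator on it is surjective. The skew field $D=(K((\hbar)),*)$ contains a Weyl algebra, so (F3) applies to it. The Taylor map
$$a\longmapsto\sum_\alpha\delta^\alpha(a)\,\zeta^\alpha/\alpha!$$
embeds $D$ in $W(K)$.

Put $O=K[[\hbar]]$. Products in $O$ are commutative unless written with $*$.

### 3.2 Systems of arrays

"Almost all $n$" refers to a fixed nonprincipal ultrafilter on $\mathbb N$. An *array* is a countable family $c=(c_j)$ of maps $\mathbb N\to O$. Two arrays are identified if, for almost all $n$, they agree at $n$ in all members at once.

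Arrays with one member are called *elements*. They form the ultrapower of $O$, which has a valuation $v$ and a residue map $x\mapsto\bar x$. A *scale* is an element of the form $n\mapsto\hbar^{k(n)}$.

A *restricted series* is an $\hbar$-adic limit of polynomials over $O$ in countably many commuting variables. A *system* is a set $\mathcal B$ of arrays that contains the scales and is closed under the following operations:

- merging two arrays;
- passing from $c$ to $(F_j(c))_j$, for a countable family of restricted series $F_j$;
- dividing an array by a scale which, for almost all $n$, divides all its members;
- inverting an element that is a unit.

The residues of the elements of $\mathcal B$ form its *residue field*. We consider two properties of systems, both inherited by subsystems and by unions of chains.

A system is **tame** if each of its arrays has a member $c_i$ such that, for almost all $n$, $c_i(n)$ divides every $c_j(n)$. In a tame system, an array whose members are each zero is zero. An array whose members are each divisible by a scale can be divided by that scale.

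A system is **compact** if the following holds whenever one of its arrays lists the coefficients of matrices $M_1(n),M_2(n),\dots$ over $O[[\zeta]]$. If each inequality $\operatorname{rank}M_j(n)\le\rho_j$ holds for almost all $n$, then for almost all $n$ they all hold.

A *family of series over $\mathcal B$* is a countable family $F_j(c,Y)$, with $F_j$ restricted and $c\in\mathcal B$. Equivalently,
$$F_j=\sum_\mu\hbar^{k_{j\mu}}c_{j\mu}Y^\mu,$$
where $(c_{j\mu})\in\mathcal B$ and, for each $j$, the integers $k_{j\mu}\ge0$ tend to infinity. Each reduction $\bar F_j$ is a polynomial.

A *Laurent series over $\mathcal B$* is a sum $\sum_{\mu\in\mathbb Z^2}\hbar^{k_\mu}c_\mu\zeta^\mu$, where $(c_\mu)\in\mathcal B$, $k_\mu\in\mathbb N$, and each set $\{\mu:k_\mu\le k\}$ is well ordered lexicographically. These series are closed under $*$.

**Lemma 8.** *Let $\mathcal B$ be tame.*

1. *A nonzero family of series over $\mathcal B$ is a scale $\nu$ times a family over $\mathcal B$ that has a unit coefficient. The same holds for Laurent series.*
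2. *Let $M$ be a matrix of Laurent series over $\mathcal B$ that has rank at most $\rho$ for almost all $n$. Then $M=M'*M''$ for two such matrices, with inner dimension $\rho$.*

*Proof.* (1) Let $\nu$ be the scale whose valuation is the least valuation of a coefficient $\hbar^{k_{j\mu}}c_{j\mu}$. For each $j$, choose $\mu$ minimizing $v(c_{j\mu})$ and put $e_j=k_{j\mu}$. Then each member of the array $(\hbar^{\min(k_{j\mu},e_j)}c_{j\mu})$ is divisible by $\nu$. Dividing this array gives the required family, with exponents $\max(k_{j\mu}-e_j,0)$.

(2) If $M\ne0$, use (1) to obtain an entry with a unit coefficient. Take its first such coefficient. The earlier coefficients form an array divisible by $\hbar$. Geometric series, first in $\zeta$ and then in $\hbar$, now give a $*$-inverse of this entry over $\mathcal B$. Use the entry as a pivot and repeat on the Schur complement, whose rank is smaller by one. ∎

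**Lemma 9.** *There is a tame and compact system $\mathcal B_0$ with residue field $K$ which contains, with each array $(c_j)$, the array $(\delta^\alpha c_j)_{\alpha,j}$.*

*Proof.* A *frame* is a tuple of scales $\lambda=(\lambda_1,\dots,\lambda_r)$ whose valuations, together with $1$, are linearly independent over $\mathbb Z$.

In a totally ordered abelian group, finitely many positive elements always lie in a monoid generated by linearly independent positive elements [10]. Also, $1$ is the least positive valuation. Hence any finitely many scales are monomials in $\hbar$ and a single frame.

Let $\mathcal B_0$ consist of the values of countable families in $K[[\hbar,\lambda]]$, over all frames $\lambda$. By Dickson's lemma, the monomials of a nonzero family have finitely many minimal elements for divisibility. In a finer frame, the one of least valuation divides the others. So the family becomes a scale times a family with an invertible member. It follows that evaluation is injective and that $\mathcal B_0$ is a tame system with residue field $K$. The derivations act on coefficients, which gives the last assertion of the lemma.

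For compactness, let all $M_j$ be given over one frame $\lambda$. The factorization of $M_j$ from Lemma 8 is a formal identity over some finer frame. By (W1), $M_j$ has rank at most $\rho_j$ over $(K[[\lambda,\hbar,\zeta]],*)$. Apply (W2) with $t_i=\lambda_i-\lambda_i(n)$. This gives all the inequalities at every $n$ for which each $\lambda_i(n)$ is divisible by $\hbar$. ∎

### 3.3 Adjoining an element

Let $\Delta$ be a subspace of $\mathbb Q\delta_1+\mathbb Q\delta_2$, with a chosen basis. Write $[x]$ for the array of all iterated $\Delta$-derivatives of $x$, including $x$ itself. A system is *$\Delta$-closed* if it contains $[c]$ whenever it contains $c$. By the chain rule, adjoining $[x]$ to a $\Delta$-closed system gives a $\Delta$-closed system.

Consider a series $g$ over $\mathcal B$, in variables $Y_\alpha$ indexed by the derivatives. An element $b$ is a *regular root* over $\mathcal B$ if, for some such $g$,
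$$g([b])=0\qquad\text{and}\qquad(\partial\bar g/\partial Y_\alpha)([\bar b])\ne0,$$
where $Y_\alpha$ has maximal order among the variables of $\bar g$. When $\Delta=0$, we call $b$ a *simple root*.

**Lemma 10.** *Let $\mathcal B$ be $\Delta$-closed.*

1. *Suppose that $\bar g$ vanishes at $[\bar y]$ and that one of its first partial derivatives does not. Then there is an element $b$ with $g([b])=0$ and $v(y-b)\ge v(g([y]))$.*
2. *Let $\Delta\ne0$ and let $b$ be a regular root. There is a subspace $\Delta'$ of codimension one such that $[b]$ lies in the system generated by $\mathcal B$ and the $\Delta'$-derivatives of finitely many elements.*
3. *A simple root whose residue lies in the residue field of $\mathcal B$ belongs to $\mathcal B$.*

*Proof.* (1) Work at a fixed $n$. For $i\ge1$, replacing $y$ by $y+\hbar^i\varepsilon$ changes $g([y])$ by $\hbar^i\ell(\varepsilon)$ modulo $\hbar^{i+1}$. Here $\ell$ is a fixed nonzero linear differential operator on $K$. Since $\ell$ is surjective, successive corrections converge to a root.

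(2) Write $g=g_0+\hbar g_1$, where $g_0$ is a polynomial of the same order $r$ as $\bar g$. The partial derivatives with respect to the variables of order $r$ are the coefficients of a nonzero form. So we can choose a decomposition $\Delta=\mathbb Q\delta\oplus\Delta'$ for which the partial derivative of $g_0$ with respect to $\delta^rY$ takes a unit value $s$ at $[b]$.

Adjoin the $\Delta'$-derivatives of $b,\delta b,\dots,\delta^rb$. Order all derivatives by total order, and then by degree in $\delta$. Differentiating $g([b])=0$ expresses each remaining derivative as
$$s^{-1}\bigl(\text{a polynomial in earlier derivatives}+\hbar\cdot\text{a series in }[b]\bigr),$$
with all coefficients in one array of $\mathcal B$. These equations have a unique solution, by induction on the $\hbar$-adic precision and on the order of derivatives. The same induction expresses the solution as a family of restricted series in $s^{-1}$, the coefficients and the adjoined derivatives.

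(3) Take $b_0\in\mathcal B$ with the same residue. Then $g(b_0+\hbar Y)/\hbar$ has the form $c_0+c_1Y+\hbar(\cdots)$, with $c_1$ a unit. Its root is a restricted series in $c_1^{-1}$ and the coefficients. ∎

Call a system *admissible* if its closure under simple roots is tame and compact. Subsystems and unions of chains of admissible systems are admissible. By Lemma 10(3), $\mathcal B_0$ is admissible.

**Proposition 11.** *If $\mathcal B$ is admissible and $\Delta$-closed, then for every element $x$ the system generated by $\mathcal B$ and $[x]$ is admissible.*

*Proof.* We use induction on $\dim\Delta$.

**Adding the regular roots.** Close $\mathcal B$ under adjoining $[b]$ for regular roots $b$. This preserves admissibility. For $\Delta=0$ this holds by definition, and otherwise it follows from Lemma 10(2) and the induction hypothesis. So we may assume that $\mathcal B$ is tame and compact and contains all its regular roots. We may also assume that $x\notin\mathcal B$.

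Let $\kappa$ be the residue field. Suppose that a nonzero polynomial over $\kappa$ vanishes at $[\bar y]$. Take one of least degree. Its nonzero partial derivatives do not vanish at $[\bar y]$. Lifting it and applying Lemma 10(1) gives a regular root with residue $\bar y$, so $\bar y\in\kappa$. In particular, $\kappa$ is algebraically closed.

A *coordinate* is an element $y=(x-b)/\lambda$, where $b\in\mathcal B$ and $\lambda$ is a scale dividing $x-b$. Of any two coordinates, one is *finer* than the other: $y=b+\lambda y'$ for suitable $b$ and $\lambda$. By the previous paragraph, there are two cases.

**Case 1: every coordinate has its residue in $\kappa$.** The *chart* of a coordinate $y$ is the set of arrays $(F_j([y]))$, for families of series $(F_j)$ over $\mathcal B$.

*Claim. A nonzero family becomes, in some finer coordinate, a scale times a family one of whose values is a unit.*

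By Lemma 8, we may assume that some $\bar F_j$ is nonzero. Let $e$ be the least order of vanishing of the $\bar F_j$ at $[\bar y]$, attained by $F$. We use induction on $e$, and there is nothing to prove if $e=0$.

Otherwise, some partial derivative $g$ of $F$ of order $e-1$ satisfies the hypothesis of Lemma 10(1). Every root $b$ of $g$ with residue $\bar y$ lies in $\mathcal B$. To see this, take $b_0\in\mathcal B$ with that residue. The reduction of $g([b_0]+\hbar Y)/\hbar$ is affine and nonconstant, so $(b-b_0)/\hbar$ is a regular root. In particular, $g([y])\ne0$.

Let $\lambda$ be the scale with valuation $v(g([y]))>0$. Lemma 10(1) gives $b\in\mathcal B$ and a coordinate $y'$ with $y=b+\lambda y'$. Normalize the family $F_j([b]+\lambda Y)$ by a scale $\nu$, as in Lemma 8. Its coefficients of degree $i$ are divisible by $\lambda^i$, and one coefficient of degree $e$ is $\lambda^e$ times a unit. So $v(\nu)\le e\,v(\lambda)$.

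- If $v(\nu)<e\,v(\lambda)$, all the new reductions have degree less than $e$.
- If $\nu=\lambda^e$, a partial derivative of order $e-1$ of the new $F$ takes the unit value $g([y])/\lambda$ at $[y']$.

In both cases the order of vanishing decreases, which proves the claim.

Let $\mathcal A$ be the union of the charts. The claim gives tameness and closure under division. It also shows that equalities between arrays of a chart hold as identities of series. Units can be inverted after a substitution $y=b+\hbar y'$. Thus $\mathcal A$ is a tame system with residue field $\kappa$.

**Case 2: for some coordinate $y$, the members of $[\bar y]$ are algebraically independent over $\kappa$.** Take polynomials $p(Y,U)$ and $q(Y)$ over $\mathcal B$, where $p$ is monic in $U$, $\bar p$ is irreducible, and $q$ has leading coefficient $1$. Let $u$ be a root of $p([y],U)$, and let $w=q([y])^{-1}$. The corresponding *chart* is the set of arrays $(F_j([y],u,w))$.

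Divide by $p$ and $Wq-1$. Their leading monomials are coprime, for a lexicographic order with $U$ largest. The remaining monomials therefore have linearly independent residues over $\kappa$. By Lemma 8, each nonzero array of the chart is a scale times an array with a unit member. Moreover, equalities between arrays hold as identities modulo $p$ and $Wq-1$.

Any finitely many elements algebraic over $\kappa([\bar y])$ lie in the residue ring of one chart, by the primitive element theorem. Inverses and simple roots lift to a chart whose residue ring is large enough, by the argument of Lemma 10(3). So the charts are directed by inclusion. Their union $\mathcal A$ is a tame system with algebraically closed residue field.

**Compactness.** In both cases, $\mathcal A$ contains $\mathcal B$ and $[x]$ and is closed under simple roots. It remains to show that $\mathcal A$ is compact. We use the notation of Case 2, with $p=U$ and $q=1$ in Case 1.

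Let the matrices $M_j(Y,U,W)$ be given in one chart, and suppose that each satisfies its rank inequality at $([y],u,w)$. Let $K_0\subset K$ be a countable field containing all $\hbar$-coefficients of these data, at all $n$. Choose a tuple $y^0$ in $O$ whose $\hbar$-coefficients are algebraically independent over $K_0$. Complete it to a solution $(y^0,u^0,w^0)$ of $p=0$ and $Wq=1$. This point lies in $\mathcal B$. Let $r_j(n)$ be the rank of $M_j(y^0,u^0,w^0)$ at $n$.

Since $\kappa$ is algebraically closed, for almost all $n$ the polynomial $\bar p$ is absolutely irreducible at $n$, and $\bar u(n)$ is a simple root. For such $n$, there is a unique solution
$$\gamma_n(t)=([y](n)+ty^0,\ u(t),\ w(t))$$
over $O[[t]]$ that equals the given point at $t=0$.

The $\hbar$-coefficients of $[y](n)+ty^0$ are also algebraically independent over $K_0$. By irreducibility, a field embedding over $K_0$ carries $(y^0,u^0,w^0)(n)$ to $\gamma_n(t)$. Hence, for all $j$ at once,
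$$r_j(n)=\operatorname{rank}M_j(\gamma_n(t))\ \ge\ \operatorname{rank}M_j(\gamma_n(0)),\tag{3}$$
where the inequality is (W2).

Now fix $j$. By Lemma 8, $M_j$ factors with inner dimension $\rho_j$ in a finer chart, and this factorization is a formal identity. For some scale $\lambda$, the point $\gamma_n(\lambda(n)t)$ lifts to the finer chart for almost all $n$. In Case 1, take $\lambda$ from the change of coordinates. In Case 2, take $\lambda=1$ and use Hensel's lemma.

So $M_j(\gamma_n(\lambda(n)t))$ has rank at most $\rho_j$. The substitution $t\mapsto\lambda(n)t$ preserves rank, by (W1). Hence $r_j(n)\le\rho_j$ for almost all $n$. Compactness of $\mathcal B$ makes these inequalities simultaneous, and (3) finishes the proof. ∎

*Proof of Theorem 6.* Suppose that for every $n$ some tuple satisfies the first $n$ conditions but not all of them. By (F3), there are such tuples $a(n)$ in $D^k$. Write $a=a'/\lambda$, with $a'$ a tuple of elements and $\lambda$ a scale.

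Adjoin all derivatives of the members of $a'$ to $\mathcal B_0$. By Proposition 11, the resulting system is compact. A $*$-product is a restricted series in the derivatives of its factors. So the system contains an array listing the Taylor coefficients of all the matrices $\lambda^{\deg M_j}M_j(a)$. Each condition holds for almost all $n$. By compactness, some $a(n)$ satisfies all of them, a contradiction. ∎

## 4 Triangular Evaluations

This section prepares the two effective ingredients. We evaluate the output letters at block triangular matrices. The diagonal blocks then have independent eigenvalues, which can be modified separately.

Fix $d$ and a nonempty open ball $\Omega\subset(\mathbb C^{d\times d})^\Gamma$. Let $\Omega_J$ be the set of block upper triangular tuples $\mathbf X$ whose diagonal blocks $X_1,\dots,X_J$ lie in $\Omega$.

A matrix is *regular* if it is a matrix over $\mathbb D$ defined on $\Omega$, or a matrix of series that converge absolutely on a norm ball around $0$ containing $\Omega$. Regular matrices can be evaluated on $\Omega_J$. For series, conjugate first to make the off-diagonal blocks small.

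The value is again block triangular, and its $(i,i')$ block depends only on the part of $\mathbf X$ between $i$ and $i'$. Evaluation respects direct sums.

**Lemma 12.** *If $\gamma\ne0$ is a regular matrix over $\mathbb D$, then there is $J_1$ such that $\gamma$ has generic rank at least $J-J_1$ on $\Omega_J$, for all $J$.*

*Proof.* Let $X\in\Omega$. The Taylor coefficients of $\gamma$ at $X^{\oplus n}$ in a direction $H$ are blocks of its value at a bidiagonal tuple, with $X^{\oplus n}$ on the diagonal and $H$ above it. So if $\gamma$ vanished on every $\Omega_J$, it would vanish near every $X^{\oplus n}$, contrary to (F2).

Let $J_1$ be least such that the $(1,1+J_1)$ block is not identically zero. At a generic point, all blocks $(i,i+J_1)$ are nonzero, and all blocks below this diagonal vanish. The bound follows. ∎

### 4.1 Twisting eigenvalues

Let $G=\operatorname{diag}(G_1,\dots,G_k)$ be a regular $r\times r$ matrix, and put $G^m=\operatorname{diag}(G_j^{m_j})$. Let $G^{\langle m\rangle}$ be the part of $G^m$ on the generalized eigenspaces of nonzero eigenvalues. It is an exponential polynomial, and it equals $G^m$ if $G$ is invertible or $m$ is large.

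Shrink $\Omega$ so that the distinct eigenvalues of the $G_j(X)$ are holomorphic functions that never meet, and the nonzero ones never vanish. A nonzero eigenvalue $\lambda$ of $G_j$ gives the character $m\mapsto\lambda^{m_j}$. Let $\Lambda$ be the group generated by these characters, and let $\Lambda_0$ be the subgroup of those that are independent of $X$. The quotient is free abelian, so
$$\mathbb T=\operatorname{Hom}(\Lambda/\Lambda_0,\mathbb C^\times)$$
is a torus. For $\tau\in\mathbb T$, obtain $G^{\langle m\rangle}[\tau](X)$ by multiplying the part with character $\chi$ by $\tau(\chi)$.

At a generic $\mathbf X\in\Omega_J$, a nonconstant eigenvalue of one diagonal block is not an eigenvalue of any other block. For $\boldsymbol\tau\in\mathbb T^J$, define $G^{\langle m\rangle}[\boldsymbol\tau](\mathbf X)$ by using $\tau_i$ on the eigenvalues of block $i$.

**Lemma 13.** *If a polynomial with meromorphic coefficients on $\Omega_J$ vanishes at $G^{\langle m\rangle}$ for all large $m$, then it vanishes at $G^{\langle m\rangle}[\boldsymbol\tau]$ for all $m$ and $\boldsymbol\tau$.*

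*Proof.* A product of characters from different blocks is independent of $\mathbf X$ only if each factor is. So the $\tau_i$ combine into one homomorphism $\tau$ on the group generated by all these characters. The map $\chi\mapsto\tau(\chi)\chi$ extends to a ring automorphism of the exponential polynomials. ∎

Let $P_i$ be the spectral projector of $G(\mathbf X)$ for the nonconstant eigenvalues of block $i$. Let $v_i$ be its $i$-th block column, and $v_i^*$ its $i$-th block row.

The matrix $P_i$ is a triangular idempotent with only one nonzero diagonal block. Hence it kills the first $i-1$ blocks, and its image lies in the first $i$ blocks. For every triangular $M$ we get
$$P_iMP_i=v_iM_{ii}v_i^*,\qquad v_i^*Mv_{i'}=0\quad(i>i').\tag{4}$$
In particular, $G^{\langle m\rangle}[\boldsymbol\tau]P_i=v_i\,G^{\langle m\rangle}[\tau_i](X_i)\,v_i^*$.

### 4.2 Expansion into terms

Let $\gamma,\alpha,M,\beta$ be regular matrices. Let $\theta(X,\tau)$ be a holomorphic $rd\times rd$ matrix that tends to $0$ along some sequence of values of $\tau$. Put $\theta_i=\theta(X_i,\tau_i)$ and $\Theta=\sum_iv_i\theta_iv_i^*$. By (4),
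$$\gamma+\alpha\Theta(1-M\Theta)^{-1}\beta=\gamma+\sum_{i_1<\dots<i_l}(\alpha v_{i_1})H_{i_1}(v_{i_1}^*Mv_{i_2})H_{i_2}\cdots H_{i_l}(v_{i_l}^*\beta),\tag{5}$$
where $l\ge1$ and $H_i=\theta_i(1-v_i^*Mv_i\theta_i)^{-1}$.

We call the summands *terms*, and the indices $i_1,\dots,i_l$ their *marks*. The term $\gamma$ has no marks.

**Lemma 14.**

1. *Expression (5) vanishes identically if and only if all its terms do.*
2. *If some term, for some $J$, is nonzero, then some term with at most $rd$ marks is nonzero.*
3. *If $G,\gamma,\alpha,M,\beta$ are matrices over $\mathbb D$, this term can be found with $J\le J_0$, where $J_0$ is computable from these matrices and $d$.*

*Proof.* (1) Let $\theta_i$ tend to $0$ outside a set of indices, and use induction on that set.

(2) Take a nonzero term with the fewest marks. Write it as $A_sB_s$, where $B_s$ begins with $H_{i_s}$. The factor $A_s$ has $rd$ columns and involves only the blocks up to $i_s$. The factor $B_s$ involves only the blocks from $i_s$ on.

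In every $A_s$ and $B_s$, use one common variable for the diagonal block $i_s$, and fresh copies of all other variables. For $s<s'$, the product $A_sB_{s'}$ is then a term with fewer marks, so it vanishes. But $A_sB_s\neq0$. Thus the span of the rows of $A_1,\dots,A_s$ increases strictly with $s$, and $l\le rd$.

(3) Among the nonzero terms with at most $rd$ marks, take one with $J$ least. A block of the inverse of a triangular matrix is a sum over increasing paths of indices. The same holds for spectral projectors, since they are contour integrals of resolvents. Different paths give different monomials in the off-diagonal blocks. By minimality, the contribution of the path $1,2,\dots,J$ is nonzero, so we may take $\mathbf X$ bidiagonal.

Consider consecutive marks $i<i'$. With scalar parameters $y,y'$, write
$$(y-G)^{-1}M(y'-G)^{-1}=bL^{-1}c,$$
where $L$ is affine in $\Gamma$ and has computable size. The factor $v_i^*Mv_{i'}$ is a double contour integral of
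$$\pm\, bL_{ii}^{-1}L_{i,i+1}\Bigl(\prod_{i<j<i'}L_{jj}^{-1}L_{j,j+1}\Bigr)L_{i'i'}^{-1}c.$$
The middle product has no poles inside the contours. So the term depends linearly on the image of this product in a fixed matrix algebra, of dimension at most $(\text{size}(L)\,d)^2(rd)^2$. This algebra is obtained by reducing $y$ and $y'$ modulo the characteristic polynomials of $G$ on the images of $P_i$ and $P_{i'}$.

Deleting consecutive factors of the product gives a term with smaller $J$, which vanishes. As in (2), the prefixes of the product are therefore linearly independent in this algebra. This bounds $i'-i$. The first and last stretches, and the term $\gamma$, are treated in the same way, with one resolvent or none. ∎

## 5 The Maximal Rank of a Pattern

**Proposition 15.** *The maximum over $m$ of the rank of a matrix (2) is computable. Hence one can compute the maximal rank of the instances of a context pattern, and decide whether $f$ vanishes on all instances of a tree pattern.*

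*Proof.* Enumerate the points $m^\circ$. For each, compute $\rho=\operatorname{rank}M(m^\circ)$ and the position of an invertible $\rho\times\rho$ submatrix, which we call the *pivot*. It suffices to give a test that succeeds exactly when $\rho$ is the maximum.

**The test.** Let $G=\operatorname{diag}(g_j)$ have size $r$. Let $q\in\mathbb Q[y]$ be the squarefree polynomial whose roots are the eigenvalues of the $g_j(X_j^0)$. The column spaces of the powers of $q(G)$ stabilize, so $q(G)^r=q(G)^{2r}E$ for some matrix $E$ over $\mathbb D$. Choose a suitable size $d$ at which $A,B,C,G,G^{-1},E$ and the inverse of the pivot at $m^\circ$ are generically defined.

Let $\mathcal V$ be the complex span of $1$ and the functions $m_j^b\lambda^{m_j}$, where $b<rd$ and $\lambda$ is an eigenvalue of $g_j(X_j^0)$. Let $h(e)=\dim\mathcal V^e$, where $\mathcal V^e$ is spanned by the products of $e$ members. Since $h$ grows polynomially, we can find $e$ such that
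$$\varepsilon:=\rho d\Bigl(\frac{h(e+1)}{h(e)}-1\Bigr)<1.$$

Next, find a set $I\subset\mathbb N^k$ of $h(e+1)$ points such that evaluation on $I$ is injective on $\mathcal V^{e+1}$, and the pivot is generically invertible in size $d$ at each point of $I$. Such a set exists because, by Lemma 5, the determinant of the pivot is a nonzero element of an integral domain containing $\mathcal V$.

For $m\in I$, the Schur complement of the pivot in $M(m)+B\Theta C$ has the form
$$\gamma+\alpha\Theta(1-M'\Theta)^{-1}\beta,$$
by the Woodbury formula. The four matrices are computable over $\mathbb D$ and generically defined in size $d$. Let $J_0$ be the largest of the bounds that Lemma 14(3) gives for $m\in I$.

The test asks whether, at a generic point of size $J_0d$, every $M(m)$ has rank at most $\rho J_0d$. This is decidable, since the minors satisfy linear recurrences of computable order in each $m_j$. If $\rho$ is the maximum, the test succeeds by (F2).

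**Soundness.** Suppose that the test succeeds although $\operatorname{rank}M(m^*)>\rho$ for some $m^*$. By Lemma 5, we may choose $m^*$ so that its pivot is also generically invertible in size $d$. Choose $\Omega$ on which all the matrices above, and the inverse of this pivot, are defined.

By semicontinuity and Lemma 13,
$$\operatorname{rank}\bigl(A+B\,G^m[\boldsymbol\tau]\,C\bigr)\le\rho Jd\quad\text{on }\Omega_J\times\mathbb T^J\tag{6}$$
holds for $J=J_0$. For $m\in I$, this says that (5) vanishes for the Schur complement above, with $\theta=G^m[\tau]-G^m$. By Lemma 14, it then vanishes for every $J$. So (6) holds for all $J$ and all $m\in I$.

The places used in Lemma 5 give a homomorphism $\chi\mapsto\chi^0$ on $\Lambda$ that fixes $\Lambda_0$. It sends each eigenvalue of $g_j(X)$ to an eigenvalue of $g_j(X_j^0)$. Fix $J$ and a generic $\mathbf X\in\Omega_J$. For each $m$, put
$$\tau_i(\chi)=\frac{\chi(X_i)(m^*-m)}{\chi^0(m^*-m)},\qquad\widetilde M(m)=A+B\,G^m[\boldsymbol\tau]\,C.$$

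The entries of $\widetilde M$ belong to $\mathcal V$. Indeed, each character $\chi$ has been replaced by a constant multiple of $\chi^0$. The Jordan blocks of $G(\mathbf X)$ have size at most $rd$ for nonconstant eigenvalues. The constant eigenvalues are roots of $q$, so their Jordan blocks have size at most $r$, by the choice of $E$.

Let $\widetilde M$ have $n$ columns, and let $R$ be its rank over the fraction field of $\mathbb C[\mathcal V]$. By (6), the vectors in $(\mathcal V^e)^n$ that it annihilates on $I$ form a space of dimension at least
$$n\,h(e)-\rho Jd\,h(e+1).$$
By the choice of $I$, it annihilates them everywhere. Such a vector is determined by $n-R$ fixed coordinates, so the dimension is at most $(n-R)h(e)$. Hence
$$R\le\rho Jd+\varepsilon J.$$

On the other hand, $\widetilde M(m^*)=M(m^*)(\mathbf X)$, and the Schur complement at $m^*$ is nonzero. By Lemma 12, $R\ge\rho Jd+J-J_1$, with $J_1$ independent of $J$. For large $J$ this is a contradiction. ∎

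## 6 Cutting Between Powers of a Loop

Since $f$ may cross a cut many times, it is not bilinear in the matrices of the two sides. The next proposition recovers the usual shortening argument of weighted automata at cuts that lie inside powers of a loop.

**Proposition 16.** *Let $z$ be a stable loop of idempotent type. One can compute a number $B(z)$ with the following property. Fix a context $p$ and a tree $t$. For loops $u,v$ of the same sort and type as $z$, let $E(u,v)$ be the assertion*
$$f(p\,z^{m_0}\,u\,z^{m_1}\,v\,z^{m_2}\,t)=0\quad\text{for all }m_0,m_1,m_2\ge1.$$
*Suppose that $(u_1,v_1),\dots,(u_k,v_k)$ are such pairs, that $E(u_i,v_j)$ holds for $i<j$, and that $E(u_j,v_j)$ fails for every $j$. Then $k\le B(z)$.*

*Proof.* Write $f_m$ for the displayed value of $f$.

**Separating the two directions.** Write $R_z$ as
$$x^\downarrow=Ty^\downarrow+Ux^\uparrow,\qquad y^\uparrow=U'y^\downarrow+T'x^\uparrow.$$
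Let $V$ and $V'$ be the coefficientwise limits of the blocks $U$ and $U'$ for $z^n$, as $n\to\infty$. They exist because finitely many runs contribute to each output word, and their coefficients are exponentially bounded. Put
$$F=(1-UV')^{-1}T,\qquad F'=(1-U'V)^{-1}T'.$$
Here and below, the inverses exist because there are no silent cycles. Decomposing runs gives $V=U+TVF'$ and $V'=U'+T'V'F$.

On each edge next to a copy of $z$, use the coordinates $\xi,\eta$ defined by
$$x^\downarrow=\xi+V\eta,\qquad x^\uparrow=V'\xi+\eta.$$
Put $W(\xi,\eta)=(V\eta,V'\xi)$. In these coordinates, $R_u$ reads
$$(\xi_{\rm top},\eta_{\rm bottom})=M_u(\xi_{\rm bottom},\eta_{\rm top}),\qquad M_u=(1-S_uW)^{-1}(S_u-W).$$
The identities above give $M_z=\operatorname{diag}(F,F')$.

Let $Q_0$ be the set of states in which some silent run finishes crossing $z$. Take a downward state $q\in Q_0$. Since $zu$ and $uz$ have the type of $z$, the run from $q$ at the top of $u$, inside $\cdots zzuzz\cdots$, is silent forever. It first reaches the bottom of $u$ in state $q$, and it enters and leaves $u$ exactly as it would if $u$ were $z$.

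Row $q$ of $M_u$ involves only the rows of $S_u$ along this run. So it equals row $q$ of $M_z$, which is the unit vector at $q$. The same holds for upward states in $Q_0$.

The constant term of $M_z$ has nonzero columns only in $Q_0$. Listing $Q_0$ last, we can therefore write
$$M_z=\begin{pmatrix}F_1&F_2\\0&1\end{pmatrix},\qquad F_1(0)=0,$$
and we put
$$M_\infty=\begin{pmatrix}0&(1-F_1)^{-1}F_2\\0&1\end{pmatrix},\qquad\Phi=M_z-M_\infty.$$
Then $\Phi(0)=0$, and $M_z^n=M_\infty+\Phi^n$ for $n\ge1$.

**Separating $u$ and $v$.** Let the vector $o$ collect, for each of the three powers of $z$, the $\xi$ at its bottom and the $\eta$ at its top. Put
$$G^m=\operatorname{diag}(\Phi^{m_0},\Phi^{m_1},\Phi^{m_2}),\qquad G_\infty=\operatorname{diag}(M_\infty,M_\infty,M_\infty).$$
The equations of the whole tree become
$$o=M_0(G_\infty o+G^mo)+\beta_0,\qquad f_m=\gamma_0+\alpha_0(G_\infty o+G^mo).$$
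Each row of $M_0$ comes from one of $p,u,v,t$, while $\alpha_0,\beta_0,\gamma_0$ come from $p$.

The vector $G_\infty o$ involves only the $Q_0$-coordinates of $o$. The rows of $M_0$ for these coordinates do not depend on $u$ or $v$. Solve for these coordinates first, treating $G^mo$ as given, and then for the others. This yields
$$f_m=\gamma+\alpha G^m(1-MG^m)^{-1}\beta,\tag{7}$$
where each entry of $\gamma,\alpha,M,\beta$ depends on at most one of $u$ and $v$. All these series have exponentially bounded coefficients.

**Passing to terms.** Choose $d$ such that the matrices in (1) for $z$, together with $g^{-1}$ and left inverses of $[P\ K]$ and $[P'\ K']$, are generically defined in size $d$. This choice depends only on $z$. Choose $\Omega$ where they are defined, and close enough to $0$ for all series under consideration to converge.

Formula (1) remains valid on $\Omega_J$, by comparison of dimensions. By Cramer's rule, $f_m(\mathbf X)$ is then a quotient of exponential polynomials whose denominator is nonzero whenever all $m_i\ge1$. So if it vanishes for large $m$, it vanishes for all such $m$. By Lemma 12, $E(u,v)$ holds if and only if, for each $J$, $f_m$ vanishes on $\Omega_J$ for all large $m$.

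No nonempty product of nonzero eigenvalues of $\Phi(X)$ is constant. Otherwise that constant would be an eigenvalue of a tensor power of $\Phi(X)$, by analytic continuation even at $X=0$, where $\Phi$ vanishes.

So the characters of $G$ lie in a pointed cone of $\Lambda/\Lambda_0$, and some homomorphism to $\mathbb Z$ is positive on all of them. Hence $\theta=G^{\langle m\rangle}[\tau]$ tends to $0$ along a sequence of values of $\tau$. Apply Lemma 13 to the numerator of (7), and then apply Lemma 14(1). We find that $E(u,v)$ holds if and only if all terms of (5) vanish, for all $J$ and $m$.

**Counting.** Here $r=3N$. By Lemma 14(2), each pair $(u_j,v_j)$ has a nonzero term with at most $rd$ marks. Taking a direct sum inserts unmarked blocks without making a term zero. So we may assume, with one common $J$ and $\ell$, that the marks of each of these terms form an initial segment of $\ell,2\ell,\dots,rd\,\ell$.

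Multiply each term by a common row and a common column of indeterminates, and clear the denominators of the $H_i$. The result is a polynomial in the entries of the factors of (5) other than the $H_i$, and in those of the diagonal matrices $v_i^*Mv_i$ of (4). The number of these entries and the degree of the polynomial are bounded in terms of $N$ and $d$. Its coefficients do not depend on $u$ or $v$.

By (7), each of these entries is the sum of a function of $u$ and a function of $v$. Let $\Psi(u)$ be the vector of all monomials, up to the degree bound, in the functions of $u$. Its length is a computable number $B(z)$.

The term chosen for $(u_j,v_j)$ gives a linear form that is nonzero at $\Psi(u_j)$. The form vanishes at $\Psi(u_i)$ for $i<j$, because $E(u_i,v_j)$ holds. So the vectors $\Psi(u_j)$ are linearly independent, and $k\le B(z)$. ∎

## 7 Deciding Equivalence

### 7.1 Factorizing the input

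We use Colcombet's deterministic version of the factorization forest theorem.

**Theorem 17** (Colcombet [6]). *For a morphism $\varphi$ from $A^+$ to a finite semigroup, one can construct a deterministic automaton that assigns one of finitely many levels to each word, with the following property. Suppose that $u,v$ are nonempty, that $w$, $wu$ and $wuv$ have the same level, and that no prefix of $wuv$ extending $w$ has a greater level. Then $\varphi(uv)=\varphi(u)$.*

Apply this to the types of the one-step contexts along each path from the root. The resulting labelling of the nodes by levels is MSO-definable. We add it to the input, and record the level in the sort.

List the sorts as $\sigma_1,\dots,\sigma_n$ by nondecreasing level. Let $\mathcal S_i$ be the semigroup of loops of sort $\sigma_i$ whose spines use only the sorts $\sigma_1,\dots,\sigma_i$. Every context occurs in a correctly labelled tree, so
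$$S_{uv}(0)=S_u(0)\qquad\text{for all }u,v\in\mathcal S_i.\tag{8}$$

A *candidate* consists of an integer $L$ and finite sets $Z_i\subseteq\mathcal S_i$ of neat loops. Given a candidate, we consider only patterns whose boxes come from these sets. A box counts as one node when we measure height.

The candidate is *valid up to height $H$* if the following holds for each $i$. Let $c_1,\dots,c_L$ be loop patterns of sort $\sigma_i$ and height at most $H$, whose spines use only $\sigma_1,\dots,\sigma_i$. Then there are a product $a=c_j\cdots c_k$ and a loop $z\in Z_i$ such that the maximal ranks of $a$, $az$ and $za$ all equal $\operatorname{rk}(z)$.

Validity up to a given height is decidable, by Proposition 15. Moreover, some candidate is valid at every height. Take the one given by Proposition 7, and apply that proposition to an instance that attains all the relevant maximal ranks at once. Such an instance exists by Lemma 5.

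### 7.2 Covering all trees by patterns

A set $Y$ of trees *covers* a set $X$ if, whenever $t\in X$ and $p$ is a context with $f(pt)\ne0$, there is $t'\in Y$ of the same sort with $f(pt')\ne0$. Covering is transitive and may be applied to subtrees. A set of patterns stands for the set of its instances.

**Proposition 18.** *From a candidate one can compute $H$ and $h$ such that, if the candidate is valid up to height $H$, then the patterns of height at most $h$ cover all trees.*

*Proof.* Let $B$ be the sum of the numbers $B(z)+2$ over all loops $z$ of the candidate. These numbers are defined, by (8). Put $h_0=0$ and
$$h_i=h_{i-1}+(B+1)\bigl((L+1)(h_{i-1}+1)+1\bigr).$$
We prove the following statement by induction on $i$.

> $(A_i)$ Let $\Pi$ be a finite set of tree patterns. The trees built from instances of $\Pi$ and letters of sorts $\sigma_1,\dots,\sigma_i$ are covered by the patterns that have at most $h_i$ levels of letters and boxes of these sorts above $\Pi$.

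The proof uses validity only up to a height that is computable from the candidate and the heights of the members of $\Pi$. The proposition is $(A_n)$ with $\Pi=\emptyset$, and $(A_0)$ is trivial.

Fix $i\ge1$. A *layer* is a letter of sort $\sigma_i$ followed by at most $h_{i-1}$ levels of letters and boxes of earlier sorts. Its remaining arguments are members of $\Pi$ or holes of sort $\sigma_i$. There are finitely many layers.

Let $\mathcal C$ be the set of tree patterns built from layers and boxes of $Z_i$ in which no path has more than $L+1$ consecutive layers. Let $\mathcal C'$ be the finite subset in which each path has at most $B$ boxes between layers. In this proof, we count only the boxes that are not inside a layer.

**Step 1: $\mathcal C'$ covers $\mathcal C$.** Fix a context $p$. Among the patterns of $\mathcal C$ that have an instance $t$ with $f(pt)\ne0$, choose one with the fewest boxes. Suppose that some path contains $B(z)+3$ occurrences of one box $[z]$.

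Write the power at each of these occurrences as $z^m\cdot z$, with $m\ge1$. Use the first and last occurrences as the outer powers in Proposition 16. Each of the other occurrences divides the part between them into a pair $(u_j,v_j)$.

These loops belong to $\mathcal S_i$ and begin with $z$, so they have the type of $z$ by (8). The chosen instance shows that $E(u_j,v_j)$ fails. For $j<k$, the trees in $E(u_j,v_k)$ come from a pattern of $\mathcal C$ with fewer boxes, so $E(u_j,v_k)$ holds. This contradicts Proposition 16. Hence the chosen pattern is in $\mathcal C'$.

**Step 2: $\mathcal C'$ covers every layer whose holes are filled from $\mathcal C'$.** Consider the patterns with a top part of at most $L+2$ levels of layers, in which each hole is filled by a box of $Z_i$ above a member of $\mathcal C'$. They form a finite set $\mathcal D$, which includes the patterns in question. We use validity up to the greatest height in $\mathcal D$.

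We show that $\mathcal C'$ covers each pattern of $\mathcal D$, by induction on the number of layers at level $L+2$ of its top part. If there are none, the pattern is in $\mathcal C$ and Step 1 applies.

Otherwise, take a path to such a layer. The layers at levels $2,\dots,L+1$ on this path, with their side subtrees, are loop patterns $c_1,\dots,c_L$. Validity gives a product $a$ of consecutive ones and a loop $z\in Z_i$.

Suppose that $f$ is nonzero on some instance, in the given context $p$. By Lemma 5, we can choose this instance so that $a$, $az$ and $za$ also have maximal rank. Then $z$ fits the chosen instance of $a$, which we again call $a$.

Lemma 4(1) gives $\operatorname{rk}(az^2a)=\operatorname{rk}(a)$. By Lemma 4(3), we may replace $a$ by $a(z^2a)^k$ for some $k\ge1$, keeping $f$ nonzero. Regard each new $z^2$ as an instance of $[z]$.

Since $a$ does not include the top layer, the subtree below the first new box is an instance of a pattern in $\mathcal C$. Replace it by an instance from $\mathcal C'$, using Step 1. The result belongs to a pattern of $\mathcal D$ with fewer layers at level $L+2$.

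**Step 3: proof of $(A_i)$.** Consider first a tree whose root is a letter of sort $\sigma_i$, outside the instances of $\Pi$. By induction on size, its maximal proper subtrees of this kind can be replaced by instances from $\mathcal C'$. Apply $(A_{i-1})$, with $\Pi\cup\mathcal C'$, to the children of the root. We obtain a layer whose holes are filled from $\mathcal C'$, so Step 2 applies. Thus $\mathcal C'$ covers all such trees.

For an arbitrary tree, replace its maximal subtrees of this kind by instances from $\mathcal C'$, and apply $(A_{i-1})$ once more. The patterns of $\mathcal C'$ have at most $h_i-h_{i-1}$ levels above $\Pi$, which gives the stated bound. ∎

*Proof of Theorem 2.* Enumerate the candidates. For each, compute $H$ and $h$ by Proposition 18, and test validity up to height $H$. Some candidate passes, as shown in Section 7.1.

For the first one that passes, the patterns of height at most $h$ cover all trees. So $f$ vanishes on all trees of final sort if and only if it vanishes on all instances of the patterns of final sort and height at most $h$. There are finitely many such patterns, and Proposition 15 decides the question for each of them. ∎

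## 8 Conclusion

We have shown that equivalence is decidable for attributed tree transducers, and for weighted tree-walking transducers with deterministic silent moves. The procedure gives no complexity bound, since its termination rests on Theorem 6. An explicit bound in Proposition 7 would be the first step towards one.

Two natural extensions are not covered. Nondeterministic silent moves break the separation of $u$ and $v$ in Proposition 16. Macro tree transducers may evaluate the same state with unboundedly many different parameter values, so a context is no longer described by a linear relation of fixed dimension.
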